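\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Blow-up with fractional dissipation]{Finite time blow-up for the
Navier-Stokes equations with fractional dissipation and smooth forcing}
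\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q35, 35B44}
\keywords{Navier-Stokes equations, fractional dissipation, blow-up.}

\begin{abstract}
For every $\gamma\in(1,2)$ we construct a smooth force on
$\bR^2\times\bT$ under which the solution of the Navier-Stokes equations
with dissipation $(-\Delta)^{\gamma/2}$, started from rest, becomes
unbounded in finite time while its energy stays bounded. The singularity
fills a line, and the blow-up exponent can be arbitrarily close to the one
given by scaling. The same holds on $\bT^d$, $d\ge3$, with a force that is
smooth in space and continuous in time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the three dimensional problem
\begin{align}
\label{nse1}
&u_t+u\cdot\nabla u+\Lambda^\gamma u+\nabla p=f,\qquad \operatorname{div}u=0,\\
\label{nse2}
&u(0,x)=0,
\end{align}
where $\Lambda=(-\Delta)^{1/2}$, $1<\gamma<2$, and $f$ is a given force.

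For $1<\gamma\le2$, the method of Kato \cite{Kato} yields local smooth
solutions. Dong and Li \cite{DL} showed for the unforced equations that a
mild solution is analytic in space as long as a scaling invariant norm of
it is finite, however large. What such a theory leaves open is whether
these norms remain finite, a question which for $\gamma=2$ goes back to
Leray \cite{Leray}. Solutions are global when $\gamma\ge5/2$ by a theorem
of Lions \cite{Lions}. For suitable weak solutions, the
$(5-2\gamma)$-dimensional measure of the singular set is zero if $\gamma=2$
(Caffarelli, Kohn and Nirenberg \cite{CKN}) or $3/2<\gamma<2$ (Tang and Yu
\cite{TY}).

Singular solutions have recently been found at two ends of the scale.
C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} obtained blow-up for
small $\gamma$ (less than $0.1$) with a force in
$L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$. For $\gamma=2$, blow-up with
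a smooth force was announced by OpenAI \cite{OA}; see Lei and Ren
\cite{LR1,LR2,LR3} for further accounts and a simplified proof. Since the
equations have no comparison principle, that theorem does not imply
blow-up for a weaker dissipation. To our knowledge no singular solution
with a regular force was known for any $\gamma\in(1,2)$.

Our main result (Theorem \ref{thm1}) gives blow-up in this whole range. We
follow the strategy of \cite{OA}: one builds a singular axisymmetric flow
which solves the equations up to the divergence of a stress, and supplies
the stress by oscillatory pulses. We claim no novelty for the pulse
mechanism, for the cone of stresses it produces, or for the use of rapid
radial oscillations to enlarge that cone; compare \cite{OA,LR1,LR2}. The
underlying instability is the short wave centrifugal instability of
Leibovich and Stewartson \cite{LS}. No result of these papers is used in
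our proofs.

The singular flow itself is of a different kind. It is a straight vortex
column, independent of the axial variable, with no radial inflow and no
stretching. It collapses onto a line, which is impossible for $\gamma=2$ by
\cite{CKN}. Such a column obeys a linear equation, and this keeps the proof
short. There are two obstacles. First, pulses can only take energy from the
flow, at each radius separately. We remove this restriction by a fast
oscillation in time which carries energy across the column, so that only
the total energy has to decrease. This uses the fact that the column has
two velocity components, in the spirit of Mooney's singular solutions of
parabolic systems \cite{Mooney}. Second, the centrifugal instability needs
an angular velocity which decreases outwards, so it cannot raise the
maximum of the angular velocity. We use a weaker instability of nearly
rigid rotation, related to that of Pedley \cite{Pedley}, to keep a thin
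shell rotating slightly faster than the axis. The nonlocal dissipation
then spins up the fluid inside the shell.

The results are stated in Section \ref{main}. Section \ref{pulses}
constructs the pulses and Section \ref{column} the column. Theorem
\ref{thm1} is proved in Section \ref{proofthm} and Corollary \ref{cor1} in
Section \ref{proofcor}.

\section{The main results}\label{main}

Let $\bT=\bR/2\pi\bZ$. On $\bR^2\times\bT$ and on $\bT^d$, the operator
$\Lambda^\gamma$ is the Fourier multiplier $|\xi|^\gamma$. We write
$H^\infty=\bigcap_mH^m(\bR^2\times\bT)$, and use cylindrical coordinates
$(r,\theta,z)$ with $z\in\bT$.

\begin{theorem}\label{thm1}
Let $1<\gamma<2$ and $\gamma-1<a<1$. There exist $t_*>0$, a force
$f\in C_c^\infty((0,\infty);H^\infty)$ and a solution
$u\in C^\infty([0,t_*);H^\infty)$ of \eqref{nse1}-\eqref{nse2} on
$\bR^2\times\bT$ such that
$$
\sup_{t<t_*}\|u(t)\|_{L^2}^2+\int_0^{t_*}\|\Lambda^{\gamma/2}u\|_{L^2}^2\,dt<\infty
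$$
and, for $t$ close to $t_*$,
\begin{equation}\label{rate}
C^{-1}(t_*-t)^{-a/\gamma}\le\|u(t)\|_{L^\infty}\le C(t_*-t)^{-a/\gamma}.
\end{equation}
As $t\to t_*$, the velocity is unbounded near every point of the axis
$\{r=0\}$.
\end{theorem}

\begin{remark}
Solutions in $C_tH^3_x$ are unique by the energy method, so
\eqref{nse1}-\eqref{nse2} has no global solution in this class.
\end{remark}

\begin{remark}
The exponent in \eqref{rate} takes every value in $(1-1/\gamma,1/\gamma)$.
By local existence in $L^\infty$, no solution can blow up with an exponent
below $1-1/\gamma$. In particular, the scaling invariant continuation
criterion $u\in L_t^{\gamma/(\gamma-1)}L_x^\infty$ fails for every smaller
time exponent.
\end{remark}

Cutting the solution off away from the axis gives a periodic version.

\begin{corollary}\label{cor1}
Let $d\ge3$ and let $\gamma,a$ be as above. There exist $t_*>0$ and a
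force $f\in C_c((0,\infty);C^\infty(\bT^d))$, smooth for $t\neq t_*$, for
which \eqref{nse1}-\eqref{nse2} has a smooth solution on
$[0,t_*)\times\bT^d$ satisfying \eqref{rate}.
\end{corollary}

\begin{remark}
The force is essential to our argument, and we prove nothing about the
unforced equations or about finite energy solutions on $\bR^3$. In
Corollary \ref{cor1} we do not obtain smoothness of $f$ in time at $t=t_*$.
\end{remark}

\textbf{Columnar fields.} We identify a pair $(T_\theta,T_z)$ with
$T_\theta e_\theta+T_ze_z$. A \emph{columnar field} is a field
$U=(r\Omega,W)$, where $\Omega(t,r)$ and $W(t,r)$ are smooth and even in
$r$. It is divergence free, $U\cdot\nabla U$ is a gradient, and
$\Lambda^\gamma U$ is columnar. The \emph{shear} of $U$, and the divergence
of a \emph{stress} $T(t,r)=(T_\theta,T_z)$, are
$$
s=\cS U=(r\Omega',W'),\qquad
\cD T=\bigl(r^{-2}(r^2T_\theta)',\ r^{-1}(rT_z)'\bigr),
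$$
where the prime is the radial derivative. We have
$\cD T=\operatorname{div}(e_r\otimes T+T\otimes e_r)$ and
\begin{equation}\label{byparts}
U\cdot\cD T+T\cdot\cS U=r^{-1}(r\,T\cdot U)'.
\end{equation}
A bar denotes the average of cylindrical components over $(\theta,z)$. For
a vector field $w$ put $w_h=(w_\theta,w_z)$, and let
$\cT(w,\tilde w)=-\frac12\overline{(w_r\tilde w_h+\tilde w_rw_h)}$. If
$\operatorname{div}w=0$, then
\begin{equation}\label{reynolds}
\overline{(w\cdot\nabla w)_h}=-\cD\cT(w,w).
\end{equation}
A radial field depending only on $(t,r)$ is a gradient, and will be
absorbed in the pressure.

We shall work with $\nu\Lambda^\gamma$ in place of $\Lambda^\gamma$, for a
small fixed $\nu>0$, on the time interval $[-1,0)$. The substitution
$u\mapsto\nu^{-1}u(t/\nu-1,x)$ leads back to \eqref{nse1}.

\section{Realization of a stress by pulses}\label{pulses}

In this section $\epsilon$ is a small parameter and
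$L\asymp\log^2\epsilon$. Functions may depend on $\epsilon$ and on other
parameters, but constants and $o(1)$ terms are uniform. A function is
\emph{tame} if each of its derivatives, including that of order zero, is
bounded by some power of $L$. It is \emph{negligible} if each derivative is
$O(\epsilon^N)$ for every $N$. Note that $e^{-cL}=O(\epsilon^N)$ for every
$N$. We write $\jb\mu=(1+\mu^2)^{1/2}$. Fix constants $C_0\ge1$ and
$m_0\in(0,1/2)$.

\begin{definition}\label{elem}
A unit vector $H\in\bR^2$ is \emph{elementary} for $(\Omega,s)$ if there is
an orthonormal basis $(l,k)$ of $\bR^2$ such that the numbers
\begin{equation}\label{AB}
A=-2\Omega\,l_\theta,\qquad B=l\cdot s-A,\qquad \vartheta=-k\cdot s
\end{equation}
are at least $L^{-C_0}$, $\sqrt{AB}\ge L\vartheta$, and $H$ is a positive
multiple of $\sqrt B\,l+m\sqrt A\,k$ for some $m\in[m_0,1-m_0]$.
\end{definition}

Here $k$ will be the initial direction of a wave vector, $\sqrt{AB}$ the
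growth rate of the wave, and $\vartheta$ the rate at which the shear tilts
it.

Let $\psi_0(x)=\exp(-1/(1-x^2))$ for $|x|<1$ and $\psi_0=0$ otherwise. Put
$\chi_0=\psi_0/(\sum_{j\in\bZ}\psi_0(\cdot-j)^2)^{1/2}$. For an interval
$I$, let $\chi_I$ be $\chi_0$ transplanted affinely from $[-1,1]$ to $I$.

\begin{proposition}\label{prop.pulse}
Let $Q=I\times J$ be a rectangle in the $(t,r)$ plane with side lengths in
$[L^{-C},1]$ and $J\subset[L^{-C},C]$. Put $\chi=\chi_I(t)\chi_J(r)$. Let
$U$ be a columnar field, tame on $I\times\bR^2$, such that
$$
(\partial_t+\nu\Lambda^\gamma)U=\cD(\chi^2\lambda H),
$$
where $\lambda(r)\ge L^{-C}$ is tame on $J$ and $H$ is a constant vector.
Assume that $H$ is elementary for some $(\Omega_0,s_0)$ with
$C^{-1}\le\Omega_0\le C$ and $|s_0|\le C$, and that for some $r_0\in J$
\begin{equation}\label{frozen}
|\Omega-\Omega_0|+|s-s_0|+|r/r_0-1|\le L^{-C_0-1}\quad\text{on }Q.
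\end{equation}
Then for each $N$ and all $\epsilon\le\epsilon_N$ there are a smooth
divergence free field $u=U+v+w$ and a pressure $p$ on
$I\times\bR^2\times\bT$ with
$$
\|\epsilon(\partial_t+\nu\Lambda^\gamma)u+u\cdot\nabla u+\nabla p\|_{C^N(I;H^N)}
\le\epsilon^N,\qquad |v|+|w|\le\epsilon^{1/4}.
$$
The field $v\in C^\infty(I;H^\infty)$ is columnar and vanishes near the
ends of $I$. The field $w$ is supported over the interior of $Q$, and
$\bar w=0$. Outside $Q$ and near the ends of $I$ we have
$\nabla p=-u\cdot\nabla u$.
\end{proposition}

\begin{proof}
Put $h=(\nu\epsilon)^{1/\gamma}$, so that
$\epsilon\nu\Lambda^\gamma=(h\Lambda)^\gamma$, and put
$$
\kappa=1-1/\gamma,\qquad 0<\kappa<1/2<1/\gamma.
$$
Fix an integer $K$, large in terms of $N$.

\emph{Step 1: phases and envelopes.} Let $(l_0,k_0)$ and $\vartheta_0$ come
from Definition \ref{elem}. Choose $(n_1,n_2)\in\bZ^2$ within distance $1$
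of $h^{-1/2}(r_0k_{0,\theta},k_{0,z})$. Let $k(r)$ be the unit vector along
$(n_1/r,n_2)$, and $l(r)$ its unit normal near $l_0$. Then
$|k-k_0|\le CL^{-C_0-1}$ on $J$. Define functions $A,B,\vartheta,m$ on $Q$
by \eqref{AB} and by $H\parallel\sqrt B\,l+m\sqrt A\,k$. By \eqref{frozen}
they differ from the constants in Definition \ref{elem} by factors
$1+o(1)$.

Define $\mu_1<\mu_2$ by $\mu_1/\jb{\mu_1}=m_0/2$ and
$\mu_2/\jb{\mu_2}=1-m_0/2$. We introduce a periodic fast time, whose period
consists of two slots of length $2\mu_2/\vartheta_0$. At the end it will be
set equal to $t/\epsilon$. Until then $\epsilon\partial_t$ is replaced by
$\partial_\tau+\epsilon\partial_t$, where $\tau$ is the fast time measured
from the beginning of the current slot. In slot $i\in\{1,2\}$ we use the
phase
$$
\phi=\beta_1\theta+\beta_2z-\tau(\beta_1\Omega+\beta_2W),\qquad
(\beta_1,\beta_2)=N_ih\,(n_1,n_2),
$$
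with a positive integer $N_i$. Thus $e^{i\phi/h}$ is single valued,
$(\partial_\tau+\Omega\partial_\theta+W\partial_z)\phi=0$, and
$$
\xi:=\nabla\phi=\varsigma(\mu e_r+k),\qquad \mu=\vartheta\tau,\qquad
\varsigma=|(\beta_1/r,\beta_2)|.
$$
We choose $N_i$ so that the positive root $\mu_*(t,r)$ of
$\jb{\mu_*}^{1+\gamma}\varsigma^\gamma=\sqrt{AB}$ equals $\mu_i+o(1)$ on
$Q$. Since $|k_z|=|l_\theta|=A/(2\Omega)$, we have $|\beta_2|\ge L^{-C}$.
Set
$$
\Gamma=\frac{\sqrt{AB}}{\jb\mu},\qquad
P=\exp\int_{\mu_*/\vartheta}^\tau(\Gamma-|\xi|^\gamma)\,d\tau',\qquad E=\chi P.
$$
As $\Gamma-|\xi|^\gamma=\sqrt{AB}\,(\jb\mu^{-1}-\jb\mu^\gamma\jb{\mu_*}^{-1-\gamma})$
and $\sqrt{AB}\ge L\vartheta/2$,
\begin{equation}\label{gauss}
P\le\exp\bigl(-cL(\mu-\mu_*)^2\bigr).
\end{equation}
Let $Q'$ be the rectangle concentric with $Q$ and scaled by $1-1/L$. Let
$\Sigma$ be the product of $Q'$ with the disjoint union of the two slots. On
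$\Sigma$ we have $E\le1$, and $\log E$ is tame. Outside $Q'$, $\chi$ is
negligible. By \eqref{gauss} and the form of $\chi_0$, there is a tame
cutoff $\zeta$, supported in the interior of $\Sigma$, such that
$E\le e^{-cL}$ wherever $\zeta\ne1$.

\emph{Step 2: classes of waves.} Let $\cM^\alpha$ consist of the tame
functions multiplied by $\epsilon^\alpha$. Let $\cW^\alpha$ consist of the
real fields over $\Sigma$ whose cylindrical components are finite sums
$$
E\sum_{j\ne0}b_j(t,r,\tau)e^{ij\phi/h},\qquad b_j\in\cM^\alpha,
$$
with a bounded range of $j$. The operators $h\nabla$ and
$\partial_\tau+\Omega\partial_\theta+W\partial_z$ preserve $\cW^\alpha$, and
$\epsilon\partial_t$ maps it into $\cW^{\alpha+\kappa}$. The divergence of
such a field vanishes if and only if
\begin{equation}\label{div}
ijE\,\xi\cdot b_j=-hr^{-1}\partial_r(rEb_{j,r})\quad\text{for all }j,
\end{equation}
and then $h^{-1}\xi\cdot b_j\in\cM^\alpha$. Consequently
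\begin{equation}\label{bilinear}
w\cdot\nabla\tilde w-\overline{w\cdot\nabla\tilde w}\in\cW^{\alpha+\tilde\alpha}
\quad\text{if }w\in\cW^\alpha,\ \tilde w\in\cW^{\tilde\alpha},\
\operatorname{div}w=0.
\end{equation}

Next we replace the dissipation by a differential operator. On the $j$th
harmonic, $(h\Lambda)^\gamma$ acts in the two planar variables as
$\mathsf a(hD)$, with the smooth symbol
$\mathsf a(\xi')=(|\xi'|^2+j^2\beta_2^2)^{\gamma/2}$. After a partition of
unity in $\theta$, we have to apply it to $be^{i\varphi/h}$, where $b$ and
the real phase $\varphi$ are tame on $\bR^2$ and $b$ has bounded support.
The result is
$$
e^{i\varphi(x)/h}(2\pi h)^{-2}\iint e^{i(x-x')\cdot\xi'/h}\,
\mathsf a\bigl(\xi'+\Xi(x,x')\bigr)b(x')\,dx'd\xi',
$$
where $\Xi(x,x')$ is the mean of $\nabla\varphi$ over the segment $[x',x]$.
Expand $\mathsf a$ to order $K$ about $\xi'=0$ and integrate by parts in
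$x'$. The Taylor polynomial gives $\mathsf a(\nabla\varphi)$ plus $h$ times
a differential operator with tame coefficients. This operator depends only
on the jet of $\nabla\varphi$ at $x$ and is covariant under rotations. The
remainder is $h^K$ times a sum of operators applied to derivatives of $b$.
Their amplitudes are tame uniformly in $\xi'$, because $K\ge2>\gamma$ and
$|\beta_2|\ge L^{-C}$. By the Calder\'on-Vaillancourt theorem
\cite{Martinez}, the $L^2$ norm of such an operator is bounded by finitely
many derivatives of its amplitude, uniformly in $h\le1$. The same applies
after differentiation, at the cost of a factor $h^{-1}$ per derivative.

We thus get a local operator $\mathcal A$ on $\cW^\alpha$ which multiplies
$b_j$ by $|j\xi|^\gamma$, up to an error in $\cW^{\alpha+1/\gamma}$. For
$w\in\cW^0$ supported in the interior of $\Sigma$, the derivatives of order
$n$ of $((h\Lambda)^\gamma-\mathcal A)w$ are $O(h^{K-n-1})$ in
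$L^2(\bR^2\times\bT)$.

\emph{Step 3: the linear problem.} The linearization at $U$ is
$$
\mathcal Lw=(\partial_\tau+\Omega\partial_\theta+W\partial_z+\epsilon\partial_t)w
+Mw+\mathcal Aw,
$$
where the derivatives act on cylindrical components and
$Mw=(-2\Omega w_\theta,\,(2\Omega+s_\theta)w_r,\,s_zw_r)$ in the order
$(r,\theta,z)$. Given $g\in\cW^\alpha$ with amplitudes $g_j$, we look for
$b_j\perp\xi$ such that
\begin{equation}\label{amp}
(\partial_\tau+M+|j\xi|^\gamma)(Pb_j)=Pg_j\quad\text{modulo multiples of }\xi.
\end{equation}
Any $b\perp\xi$ has the form $b_r(e_r-\mu k)+b_l\,l$, and a direct
computation gives
$$
(\partial_\tau b+Mb)\cdot(e_r-\mu k)=\partial_\tau(\jb\mu^2b_r)+Ab_l,\qquad
(\partial_\tau b+Mb)\cdot l=\partial_\tau b_l+Bb_r.
$$
Hence, if we write
$$
b_j=\frac{X}{\sqrt B\,\jb\mu}(e_r-\mu k)-\frac Y{\sqrt A}\,l,
\qquad d_j=(|j|^\gamma-1)|\xi|^\gamma\ge0,
$$
then \eqref{amp} becomes
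\begin{equation}\label{ode}
\begin{aligned}
\partial_\tau X&=\Gamma(Y-X)-\mu\vartheta\jb\mu^{-2}X-d_jX+g_X,\\
\partial_\tau Y&=\Gamma(X-Y)-d_jY+g_Y,
\end{aligned}
\end{equation}
with $g_X,g_Y\in\cM^\alpha$. The matrix of this system is tame, symmetric
and nonpositive, and the slots have length at most $L^C$. By Duhamel's
formula and induction on the number of derivatives, data in $\cM^\alpha$ at
$\tau=0$ give a solution in $\cM^\alpha$.

In slot $i$ we take the data $X=Y=c_i(t,r)$ for $j=\pm1$, where
$c_i\in\cM^\alpha$ is real, and zero data for the other $j$. We then enforce
\eqref{div} by adding
$-h(ij\beta_2rE)^{-1}\partial_r(rEb_{j,r})\,e_z$ to $b_j$. Call the
resulting field $\mathsf S(g,c)\in\cW^\alpha$. It is divergence free and
linear in $(g,c)$. The multiple of $\xi$ left in \eqref{amp} is the leading
term of the gradient of a scalar wave of class $\cW^{\alpha+1/\gamma}$. So
for a suitable $p$ of this class,
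\begin{equation}\label{solve}
\mathcal L\,\mathsf S(g,c)+\nabla p-g\in\cW^{\alpha+\kappa}.
\end{equation}

We now compute the stress of the free waves. Consider \eqref{ode} with
$j=1$, $g=0$ and data $X=Y=1$. The quotient $q=X/Y$ satisfies
$\partial_\tau q=\Gamma(1-q^2)-\mu\vartheta\jb\mu^{-2}q$, so it stays in
$[1-\vartheta/\sqrt{AB},1]$. Then $\partial_\tau Y\ge-\vartheta Y$, and
$c\le Y\le1$. Moreover
$$
-b_rb_h=\frac{XY}{\sqrt A\,B\jb\mu}
\Bigl(\sqrt B\,l+\frac{q\mu}{\jb\mu}\sqrt A\,k\Bigr).
$$
Let $G_i(t,r)$ be the integral of $-2P^2b_rb_h$ over slot $i$, divided by the
period. We have $P\ge1/2$ on a $\tau$-interval of length $c$. By
\eqref{gauss}, the set $|\mu-\mu_*|\ge L^{-1/4}$ contributes less than any
power of $1/L$. Therefore $G_i$ is tame and
$$
G_i=\lambda_i\bigl(\sqrt B\,l+m_i\sqrt A\,k\bigr),\qquad\lambda_i\ge L^{-C},\qquad
m_i=\mu_i/\jb{\mu_i}+o(1).
$$
Since $m_1+m_0/4\le m\le m_2-m_0/4$, we have $|\det(G_1,G_2)|\ge L^{-C}$ and
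\begin{equation}\label{lead}
\epsilon\lambda H=(c^0_1)^2G_1+(c^0_2)^2G_2,\qquad
c_i^0\in\cM^{1/2},\quad c_i^0\ge\epsilon^{1/2}L^{-C}.
\end{equation}
Put $w^0=\mathsf S(0,c^0)$, and let $\avg$ denote the mean over the fast
period. For $c\in\cM^\alpha$,
\begin{equation}\label{polar}
\avg\cT\bigl(w^0,\mathsf S(0,c)\bigr)-\chi^2\sum_ic^0_ic_iG_i
\in\chi^2\cM^{1/2+\alpha+1/\gamma}.
\end{equation}

\emph{Step 4: iteration.} To a wave $w\in\cW^{1/2}$ we attach the columnar
field
$$
v[w]=\sum_{n=0}^{K-1}(-\epsilon)^n(\partial_t+\nu\Lambda^\gamma)^n
\partial_\tau^{-n-1}\cD(Z-\avg Z),\qquad Z=\zeta^2\cT(w,w).
$$
Here $Z$ is extended by zero, and $\partial_\tau^{-1}$ is the periodic
primitive with mean zero. All derivatives of $v[w]$ are $O(\epsilon L^C)$ in
$L^2\cap L^\infty$, and in the same sense
\begin{equation}\label{meaneq}
\bigl(\partial_\tau+\epsilon(\partial_t+\nu\Lambda^\gamma)\bigr)v[w]
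=\cD(Z-\avg Z)+O(\epsilon^K).
\end{equation}
The two residuals to be made small are
\begin{align*}
\mathcal R_1&=\mathcal Lw+\nabla p+v[w]\cdot\nabla w+w\cdot\nabla v[w]
+w\cdot\nabla w-\overline{w\cdot\nabla w},\\
\mathcal R_2&=\avg\cT(w,w)-\epsilon\chi^2\lambda H.
\end{align*}
We claim that for each $\alpha\in\{\kappa,2\kappa,\dots\}$ there are a
divergence free $w\in w^0+\cW^{1/2+\kappa}$ and a scalar wave $p$ such that
\begin{equation}\label{induct}
\mathcal R_1\in\cW^{1/2+\alpha},\qquad\mathcal R_2\in\chi^2\cM^{1+\alpha}.
\end{equation}
For $\alpha=\kappa$ take $w=w^0$. Then \eqref{induct} follows from
\eqref{bilinear} and \eqref{solve}-\eqref{polar}, together with the fact
that $v[w]\cdot\nabla$ raises the order by $1-1/\gamma=\kappa$.

Assume \eqref{induct}. By \eqref{lead} and the bound on $\det(G_1,G_2)$,
there is $c\in\cM^{1/2+\alpha}$ such that
$$
2\chi^2\sum_ic_i^0c_iG_i=-\mathcal R_2
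-2\avg\cT\bigl(w^0,\mathsf S(-\mathcal R_1,0)\bigr).
$$
Add $\tilde w=\mathsf S(-\mathcal R_1,c)\in\cW^{1/2+\alpha}$ to $w$, and add
the pressure from \eqref{solve} to $p$. The new $\mathcal R_2$ consists of
twice the error in \eqref{polar} and of
$\avg\cT(2w-2w^0+\tilde w,\tilde w)$, so it lies in
$\chi^2\cM^{1+\alpha+\kappa}$. The increment
$\tilde v=v[w+\tilde w]-v[w]$ lies in $\cM^{1+\alpha}$. The new
$\mathcal R_1$ consists of the error in \eqref{solve}, the interactions of
$v[w]$ with $\tilde w$ and of $\tilde v$ with $w+\tilde w$, and the
wave-wave terms containing $\tilde w$. The last have order $1+\alpha$ by
\eqref{bilinear}, and the others have order $1/2+\alpha+\kappa$. This proves
the claim.

\emph{Step 5: conclusion.} Take $\alpha\ge K$ and $v=v[w]$. Replace $p$ by
$\zeta p$, and $w$ by the divergence free field
$\zeta w-\partial_z^{-1}(w_r\partial_r\zeta)e_z$, both extended by zero. On
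$\Sigma$ these changes are negligible, and the new fields are smooth and
periodic in the fast time. Insert $u=U+v+w$ into the equation. The nonzero
harmonics of the residual are $\mathcal R_1$ and
$((h\Lambda)^\gamma-\mathcal A)w$, up to negligible terms of bounded
support. By \eqref{reynolds} and \eqref{meaneq}, the tangential part of its
mean is $-\cD\mathcal R_2+O(\epsilon^K)$. The radial part of the mean is
absorbed in the pressure. Setting the fast time equal to $t/\epsilon$ costs
a fixed power of $\epsilon$ per derivative. The proposition follows if $K$
is large enough.
\end{proof}

\section{A collapsing vortex column}\label{column}

For $-1\le t<0$ put
$$
\delta=|t|^{1/\gamma},\qquad\rho=r/\delta,\qquad\sigma=-\log|t|.
$$
The \emph{profiles} of a columnar field $U$ and of a stress $T$ are
$\delta^aU$ and $\delta^{a+\gamma-1}T$, regarded as functions of
$(\sigma,\rho)$. We first neglect the dissipation. For the profiles, which
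we denote by the same letters, the equation $\partial_tU=\cD T$ reads
\begin{equation}\label{prof}
\partial_\sigma U+\gamma^{-1}(a+\rho\partial_\rho)U=\cD T.
\end{equation}
For any $\Psi(\sigma,\rho)\in\bR^2$ vanishing near $\rho=0$, a solution of
\eqref{prof} is given by
\begin{equation}\label{pot}
U=\cD\Psi,\qquad T=\partial_\sigma\Psi+\gamma^{-1}(a-1+\rho\partial_\rho)\Psi.
\end{equation}

Put $R=R(s)=|s|^2/(2\Omega|s_\theta|)$. The \emph{weak cone condition} is
\begin{equation}\label{cone}
\Omega>0,\qquad s_\theta<0,\qquad T\cdot s>0,\qquad R\sin^2\angle(T,s)<1.
\end{equation}
The \emph{cone condition} is \eqref{cone} together with $R>1$. Both depend
on $T$ only through its direction $\hat T=T/|T|$.

\begin{lemma}\label{lem.weak}
There is a smooth solution $(U,T)$ of \eqref{prof}, $2\pi$-periodic in
$\sigma$, with the following properties.
\begin{enumerate}
\item[(i)] Near $\rho=0$ it does not depend on $\sigma$. At $\rho=0$ we have
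$\Omega>0$, $W>0$, $W''>0$ and $0<-2\Omega\Omega''<(W'')^2$.
\item[(ii)] $T=0$ for $\rho\ge2$, and $\hat T=(-1,0)$ for $\rho<2$ close to
$2$. We give $\hat T$ the same value at $\rho=2$.
\item[(iii)] The weak cone condition holds for $0<\rho\le2$.
\item[(iv)] $U$ does not depend on $\sigma$ near $\rho=2$, and
$U=(\rho^{-a},0)$ for $\rho\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a stationary profile.} For $U=(V,W)$ independent of $\sigma$,
equation \eqref{prof} is solved by
\begin{equation}\label{stat}
\gamma\rho^2T_\theta=\rho^3V-(3-a)\int_0^\rho Vx^2\,dx,\qquad
\gamma\rho T_z=\rho^2W-(2-a)\int_0^\rho Wx\,dx.
\end{equation}
Take a smooth function $\omega_1$ with $\omega_1=\rho^2/2$ on $[0,1]$,
$\omega_1>0>\omega_1'$ on $[3/2,2)$, and $\omega_1=0$ on $[2,\infty)$. Let
$\Omega_1=\rho^{-1-a}+c_1\rho^{-3}\omega_1'$. For small fixed $c_1>0$ we
have $-2<\rho\Omega_1'/\Omega_1<0$ on $(0,2]$. For $V=\rho\Omega_1$, formula
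\eqref{stat} gives
$\gamma\rho^2T_\theta=c_1(\rho\omega_1'-(3-a)\omega_1)$. This is negative on
$[3/2,2)$ and zero beyond.

Now put $\Omega(\rho)=\Omega_1((\rho^2+\varrho^2)^{1/2})$ on $[0,1/2]$, and
$\Omega=\Omega_1$ on $[1,\infty)$. On $[1/2,1]$ interpolate so that
$\int_0^1(\Omega-\Omega_1)\rho^3d\rho=0$, and so that $\Omega\to\Omega_1$ in
$C^1([1/2,1])$ as $\varrho\to0$. Then $T_\theta$ is unchanged for
$\rho\ge1$. For small $\varrho$ we have $\Omega''(0)<0$ and
$-2<\rho\Omega'/\Omega<0$ on $(0,2]$. With $W=0$, identity \eqref{byparts}
gives
\begin{equation}\label{energy}
\gamma\int_0^2T\cdot s\,\rho\,d\rho=(1-a)\int_0^2|U|^2\rho\,d\rho-2|U(2)|^2.
\end{equation}
Since $a<1$ and $\Omega_1\ge c_1\rho^{-2}$ near $0$, this tends to $+\infty$
as $\varrho\to0$. Fix $\varrho$ so that it is positive.

Next take a smooth $W_1$ supported in $[0,1)$, with $W_1=1+\rho^2$ near $0$
and $\int W_1\rho\,d\rho=0$. We have
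$$
R=\frac{|s_\theta|}{2\Omega}+\frac{(W')^2}{2\Omega|s_\theta|},\qquad
|s_\theta|\ge c\rho^2\ \text{ on }(0,2].
$$
So for $W=c_2W_1$ with small fixed $c_2>0$, we have $\sup_{(0,2]}R<1$, and
\eqref{energy} is still positive. Finally let $\omega_2$ be smooth, even,
supported in $[-1,1]$ and nondecreasing on $[0,1]$, with $\omega_2''(0)$
large. Add to $W$ the function $\rho_1^2\omega_2(\rho/\rho_1)$, and a bump
of size $O(\rho_1^4)$ in $[1/2,1]$ which restores $\int W\rho\,d\rho=0$. If
$\rho_1$ is small, then (i), (ii) and (iv) hold, and $R<1$ on $[\rho_1,2]$.
On $(0,2\rho_1]$ we have, uniformly in $\rho_1$,
$$
s_z\asymp T_z\asymp\rho,\qquad -s_\theta\asymp\rho^2,\qquad|T_\theta|\le C\rho^2.
$$
Thus $T\cdot s\asymp\rho^2$ and $R\sin^2\angle(T,s)\le C\rho^2$ there. For
small $\rho_1$ it follows that \eqref{cone} holds on $(0,2\rho_1]$ and that
$\int_{\rho_1}^2T\cdot s\,\rho\,d\rho>0$. Call this solution $(U^*,T^*)$,
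and its shear $s^*$.

\emph{Step 2: transport of energy.} It remains to make $T\cdot s$ positive
pointwise. Choose a smooth $q>0$ on $[\rho_1,2)$ which equals $T^*\cdot s^*$
near both ends and has the same integral against $\rho\,d\rho$. Then
$q-T^*\cdot s^*=\rho^{-1}(\rho\mathsf J)'$ with
$\mathsf J\in C_c^\infty(\rho_1,2)$. Take $\zeta\in C_c^\infty(\rho_1,2)$
equal to $1$ on the support of $\mathsf J$, and $\varphi$ with
$\varphi'=2\mathsf J/|s^*|^2$. For a large integer $N$ put
$$
\Psi_1=N^{-1}\zeta\sin(N^2\sigma+\varphi)\,(s^*)^\perp,\qquad
F=\partial_\sigma\Psi_1\cdot\cS\cD\Psi_1.
$$
Then $F$ is a fixed smooth function of $(N^2\sigma,\rho)$. By
\eqref{byparts},
$$
F=\rho^{-1}(\rho\,\partial_\sigma\Psi_1\cdot\cD\Psi_1)'
-\tfrac12\partial_\sigma|\cD\Psi_1|^2.
$$
The mean of $\partial_\sigma\Psi_1\cdot\cD\Psi_1$ in $\sigma$ is
$\frac12\zeta^2\varphi'|s^*|^2=\mathsf J$. Hence $F$ has mean
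$F_0=q-T^*\cdot s^*$. Let $\Psi_2$ be the periodic function with mean zero
such that $\partial_\sigma\Psi_2=(F_0-F)s^*/|s^*|^2$. It is $O(N^{-2})$
with all its $\rho$-derivatives. Add to $(U^*,T^*)$ the solution
\eqref{pot} with $\Psi=\Psi_1+\Psi_2$. Nothing changes off the support of
$\zeta$. On the support, $\Omega$ and $s$ change by $O(1/N)$, so that
$\Omega>0$, $s_\theta<0$ and $R<1$ persist. Since
$\partial_\sigma\Psi_1\perp s^*$,
$$
T\cdot s=T^*\cdot s^*+F+(F_0-F)+O(1/N)=q+O(1/N).
$$
This is positive for large $N$, which proves (iii).
\end{proof}

\begin{lemma}\label{lem.cone}
There is a smooth solution $(U^0,T^0)$ of \eqref{prof}, periodic in $\sigma$
and bounded with all derivatives, which satisfies (i) and (ii) above and the
cone condition for $0<\rho\le2$.
\end{lemma}

\begin{proof}
Start from the solution of Lemma \ref{lem.weak}. By (i), $R\ge1+c$ on some
interval $(0,2\rho_2]$. On the compact set of $(\sigma,\rho)$ with
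$\rho_2\le\rho\le2$, we construct smooth loops $S(\sigma,\rho,\cdot)$ with
mean $s$ along which the cone condition holds. In this proof $\avg$ is the
mean over $y\in\bT$. Let
$$
\pi(y)=\frac{\hat T\cdot s}{\hat T_z}
\Bigl(\frac{e^{\lambda\hat T_z\sin y}}{\avg e^{\lambda\hat T_z\sin y}}-1\Bigr),
$$
which is smooth also where $\hat T_z=0$ and has mean zero. The function
$\avg e^{2x\sin y}/(\avg e^{x\sin y})^2-1$ is comparable to
$\min(x^2,|x|^{1/2})$. So we can fix $\lambda$ such that
$R_1:=\avg\pi^2/(2\Omega|s_\theta|)\ge2$ everywhere. For $0\le b\le1$ put
$\tilde s=s+b\pi e_z$. Then $\tilde s_\theta=s_\theta$,
$\hat T\cdot\tilde s\ge c>0$, and
$$
\bar R:=\avg R(\tilde s)=R(s)+b^2R_1.
$$
By compactness there is a small $c_3>0$ such that
$(1+3c_3)\sin^2\angle(\hat T,\tilde s)<1$ for all $b$ and $y$, and
$R(s)>1+2c_3$ for $\rho\le2\rho_2$. Let $0\le\zeta\le1$ be smooth, equal to
$1$ on $(-\infty,1+c_3]$ and to $0$ on $[1+2c_3,\infty)$. Choose
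$$
b=\zeta(R(s))\bigl((1+3c_3-R(s))/R_1\bigr)^{1/2},
$$
understood as $0$ where $\zeta(R(s))=0$. Then $\bar R>1$ everywhere, and
$\bar R\le1+3c_3$ where $b\neq0$. Define $S=\bar R\,\tilde s/R(\tilde s)$,
regarded as a function of the new angle
$y'=\bar R^{-1}\int_0^yR(\tilde s)$. Its mean in $y'$ is
$\avg\tilde s=s$. Since $R$ is homogeneous of degree one in $s$, we have
$R(S)=\bar R$. Hence $(\Omega,S,\hat T)$ satisfies the cone condition.

The difference $S-s$ vanishes near $\rho_2$, and we extend it by zero to
smaller $\rho$. At $\rho=2$ it is a function $S_\infty(y')$ independent of
$\sigma$. In a small left neighborhood of $\rho=2$ we interpolate between
$S-s$ and $(\rho/2)^{-1-a}S_\infty$, and we use the latter expression from
some $\rho_3<2$ onwards. If the neighborhood is small, the cone condition
persists. Call the result $S_1(\sigma,\rho,y')$. For a large integer $N$ put
$$
\Psi=\Bigl(\frac\rho{\gamma N}\Bigr)^2(\partial_{y'}^{-2}S_1)
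\bigl(\sigma,\rho,N(\gamma\log\rho-\sigma)\bigr),
$$
and add the solution \eqref{pot}. The operator
$\partial_\sigma+\gamma^{-1}\rho\partial_\rho$ annihilates the phase. So $T$
changes by $O(N^{-2})$ on $[\rho_2,\rho_3]$ and does not change elsewhere.
The function $\Omega$ changes by $O(1/N)$, and the new shear is
$s+S_1+O(1/N)$. The lemma follows for large $N$.
\end{proof}

We now restore the dissipation and remove the stress from the axis. From
here on
$$
L=L(t)=(n+2)^2\qquad\text{if }\ 2^{-n-1}<\delta(t)\le2^{-n}.
$$
For a stress $T$ in the original variables let
$$
\cE[T](t)=\int_{-1}^te^{-\nu(t-t')\Lambda^\gamma}\cD T(t')\,dt'.
$$
We shall repeatedly use the inequality
\begin{equation}\label{sum}
\int_{-1}^t(t-t')^{-\alpha}|t'|^{\alpha-1}\delta(t')^{-\beta}L(t')^p\,dt'
\le C\delta(t)^{-\beta}L(t)^p,
\end{equation}
valid for $0\le\alpha<1$, $\beta>0$ and $p\in\bR$ by dyadic summation. It
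shows that if the profile of $\cD T$ is tame, then so is the profile of
$\cE[T]$; time derivatives are estimated from the equation.

\begin{proposition}\label{prop.column}
For small enough $\nu>0$ there is a smooth stress $T^1$ such that the
profiles of $T^1$ and of $U^1=\cE[T^1]$ are bounded and tame, and $T^1$ is
supported in $cL^{-2}\le\rho\le2$. For suitable $C_0,m_0$ and all $t$ close
to $0$, the profiles have the following properties.
\begin{enumerate}
\item[(a)] $C^{-1}\le\Omega\le C$ and $|s|\le C$ for $\rho\le2$.
\item[(b)] If $T^1(\sigma,\rho_*)\ne0$, there are vectors $H_\pm$,
elementary for $(\Omega,s)(\sigma,\rho_*)$ and with
$|\det(H_+,H_-)|\ge L^{-C}$, such that $T^1(\sigma,\rho)$ is a nonnegative
combination of $H_\pm$ whenever $|\rho-\rho_*|\le L^{-C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: three radial functions.} Let $g_0\ge0$ be a nonzero smooth
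function supported in $1/8\le y\le1/4$. Let $0\le g_1\le1$ be smooth, equal
to $1$ for $y\le2$ and to $0$ for $y\ge3$. Regarded as radial functions on
$\bR^6$, they satisfy $|\Lambda^{2-\gamma}g_i|\le C\jb y^{\gamma-8}$. Also
$\Lambda^{2-\gamma}g_0\le-cy^{\gamma-8}$ for $y\ge1/2$, by the singular
integral formula for $\Lambda^{2-\gamma}$. Fix $K_1$ so large that
\begin{equation}\label{sub}
\Lambda^{2-\gamma}(g_1+K_1g_0)\le0\quad\text{in }\bR^6\text{ for }y\ge1/2.
\end{equation}
Let $g_2=\Phi(y^{-2})$, where $\Phi$ is smooth, concave and nondecreasing,
$\Phi(x)=x$ for $x\le1/2$, and $\Phi(x)=1$ for $x\ge2$. Then $g_2=1$ for
$y\le1/\sqrt2$, and $0\le1-g_1\le2(1-g_2)$. In $\bR^4$ we have
$\Lambda^{2-\gamma}y^{-2}=cy^{\gamma-4}$ with $c>0$. Concavity and the
singular integral formula give, as in \cite{CC},
$\Lambda^{2-\gamma}g_2>\Phi'(y^{-2})\,cy^{\gamma-4}$, where the right-hand
side is $0$ near the origin. As $g_2-y^{-2}$ is integrable with compact
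support, we conclude that
\begin{equation}\label{super}
\Lambda^{2-\gamma}g_2\asymp\jb y^{\gamma-4}\quad\text{in }\bR^4.
\end{equation}

Write the profile of $T^0$ as $(\rho^2F,\rho G)$. The functions $F$ and $G$
are smooth and even. By \eqref{stat} and (i), their values $F(0)$ and $G(0)$
on the axis are positive constants. Put $\eta=(2+\sigma)^{-4}\asymp L^{-2}$
and $y=\rho/\eta$. We define $T^1$ by its profile
$$
T^1=\Bigl(\rho^2F\,\bigl(1-g_1(y)-K_1g_0(y)\bigr),\
\rho G\,\bigl(1-g_2(y)+K_2\eta^{\gamma/2}g_0(y)\bigr)\Bigr),
$$
where the constant $K_2$ will be chosen last. This profile is bounded and
tame, and has the stated support. So the profile of $U^1$ is tame. It is
bounded by \eqref{sum} with $\alpha=1/\gamma$, since $\cD T^1$ is a
divergence and the kernel of $\nabla e^{-t\Lambda^\gamma}$ has $L^1$ norm
$Ct^{-1/\gamma}$.

\emph{Step 2: asymptotics of $U^1$.} We claim that for $t$ close to $0$ the
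profile $(\rho\Omega,W)$ of $U^1$ satisfies
\begin{equation}\label{asym}
|\Omega-\Omega^0|+\Bigl|\frac{(\Omega-\Omega^0)'}\rho-Z_1\Bigr|
+\Bigl|\frac{(W-W^0)'}\rho-Z_2\Bigr|\le C\nu,
\end{equation}
where $C$ depends only on $U^0$, and
\begin{align*}
Z_1&=\nu^{-1}F(0)\,\eta^{\gamma-2}\,\Lambda^{2-\gamma}(g_1+K_1g_0)(y)
&&\text{(in }\bR^6),\\
Z_2&=\nu^{-1}G(0)\,\eta^{\gamma-2}\,\Lambda^{2-\gamma}(g_2-K_2\eta^{\gamma/2}g_0)(y)
&&\text{(in }\bR^4).
\end{align*}
We prove this in the original variables. Since $\cD T^0=\partial_tU^0$,
$$
\cE[T^0](t)-U^0(t)=-e^{-\nu(t+1)\Lambda^\gamma}U^0(-1)
-\nu\int_{-1}^te^{-\nu(t-t')\Lambda^\gamma}\Lambda^\gamma U^0\,dt'.
$$
By \eqref{sum}, the profile of this difference has $C^3$ norm at most
$C\nu+o(1)$ as $t\to0$. The $C^3$ norm of a columnar field controls
$\Omega$, $\Omega'/r$ and $W'/r$.

It remains to study $\cE[T^1-T^0]=(r\Omega^c,W^c)$. Write
$T^0-T^1=(r^2h_1,rh_2)$. Recall that a radial Fourier multiplier acts on
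$x_jg(|x|)$ in $\bR^d$ as it acts on $g(|x|)$ in $\bR^{d+2}$. Hence
$(\partial_t+\nu\Lambda^\gamma)\Omega^c=-\operatorname{div}(xh_1)$ in
$\bR^4$. As $|xh_1|\le C\eta\delta^{-a-\gamma}$, inequality \eqref{sum} gives
$\Omega^c=o(\delta^{-a-1})$. Differentiating the equations for $\Omega^c$
and $W^c$, we get
$$
(\partial_t+\nu\Lambda^\gamma)\frac{(\Omega^c)'}r=\Lambda^2h_1\ \text{ in }\bR^6,
\qquad
(\partial_t+\nu\Lambda^\gamma)\frac{(W^c)'}r=\Lambda^2h_2\ \text{ in }\bR^4.
$$
We treat the second equation; the first is handled in the same way, with
one more factor $\delta^{-1}$. Integration by parts in time yields
$$
\nu\frac{(W^c)'}r=\Lambda^{2-\gamma}h_2(t)+O(1)
-\int_{-1}^t\Lambda^{2-\gamma}e^{-\nu(t-t')\Lambda^\gamma}\partial_th_2\,dt'.
$$
We have $|\partial_th_2|\le C|t|^{-1}\delta^{-a-\gamma}\jb y^{-2}$. Since
$\gamma>1$, there is a large $q$ with $\alpha=(2-\gamma+4/q)/\gamma<1$. By
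the $L^q$-$L^\infty$ estimate for the semigroup, the integrand is at most
$$
C(t-t')^{-\alpha}|t'|^{-1}\delta^{-a-\gamma}(\eta\delta)^{4/q}
=C(t-t')^{-\alpha}|t'|^{\alpha-1}\delta^{-a-2}\eta^{4/q},
$$
with $\delta$ and $\eta$ taken at $t'$. So the integral is
$o(\delta^{-a-2})$ by \eqref{sum}. In the first term we may replace $G$ by
$G(0)$ with an error of the same order. Indeed, the resulting change in
$\delta^{a+\gamma}h_2$ is $O(\eta)$ in the $C^1$ norm with respect to
$\rho$, and $2-\gamma<1$. This proves \eqref{asym}.

In $\bR^4$ we have $|\Lambda^{2-\gamma}g_0|\le C\jb y^{\gamma-6}$. So by
\eqref{super}, for $t$ close to $0$,
\begin{equation}\label{Z}
Z_2\asymp\eta^{\gamma-2}\jb y^{\gamma-4},\qquad
|Z_1|\le C\eta^{\gamma-2}\jb y^{\gamma-8},
\end{equation}
with constants depending on $\nu$ but not on $K_2$. In particular
$Z_1=o(Z_2^2)$, $\rho Z_2=o(1)$ and $\rho^2Z_1=o(1)$, uniformly in $\rho$.
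Property (a) follows for small $\nu$.

\emph{Step 3: the region $y\ge1/2$.} We claim that at points of this region
where $T^1\ne0$,
\begin{equation}\label{margin}
T^1\cdot s>0,\quad s_\theta\le-c\rho^2,\quad R\ge1+c,\quad
R\sin^2\angle(T^1,s)\le1-c.
\end{equation}
First let $\rho\le\rho_0$, with $\rho_0$ small. By (i), \eqref{sub} and
\eqref{asym}, for small $\nu$ we can write
$$
s_\theta=-\rho^2(z_1+|Z_1|),\qquad s_z=\rho(z_2+Z_2),
$$
where $z_1\asymp z_2\asymp1$ and $z_2^2\ge2(1+c)\Omega z_1$. As $Z_2>0$ and
$Z_1=o(Z_2^2)$, we get $s_z^2\ge2(1+c)\Omega|s_\theta|$, and so $R\ge1+c$.
Moreover $0<s_z\le C\rho_0+o(1)$ and $|T^1_\theta|\le C\rho T^1_z$. Hence
$T^1\cdot s>0$, and
$$
R\sin^2\angle(T^1,s)\le\frac{(|s_\theta|+C\rho s_z)^2}{2\Omega|s_\theta|}
\le Cs_z^2.
$$
These constants do not depend on $\rho_0$ or $\nu$. Fix $\rho_0$ so that the
last expression is at most $1/2$. For $\rho_0\le\rho<2$, the terms $Z_1$,
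$Z_2$ and $\hat T^1-\hat T^0$ tend to zero uniformly. So if $\nu$ is small,
\eqref{margin} follows there from Lemma \ref{lem.cone}, \eqref{asym} and
compactness. This fixes $\nu$.

Put $\hat s=s/|s|$. The choice $l=\hat s$ in \eqref{AB} gives $A=|s|/R$ and
$B=|s|(1-1/R)$, and both are at least $c\rho^2\ge L^{-C}$. The stress $T^1$
is a positive multiple of $\sqrt B\,\hat s+m\sqrt A\,\hat s^\perp$, where
$$
1-m^2=\frac{1-R\sin^2\angle(T^1,s)}{\cos^2\angle(T^1,s)}\ge c.
$$
Fix $m_+\in(\sqrt{1-c},1)$. Let $H_\pm$ be the unit vectors along
$\sqrt B\,\hat s\pm m_+\sqrt A\,\hat s^\perp$, evaluated at $\rho_*$. Since
the profile of $U^1$ is tame, they have the spanning property in (b). To see
that they are elementary, take
$$
l=\hat s\cos\omega\pm\hat s^\perp\sin\omega,\qquad
k=-\hat s\sin\omega\pm\hat s^\perp\cos\omega,
$$
where $\omega$ is a high fixed power of $1/L$. Then
$\vartheta=|s|\sin\omega$, while $A$, $B$ and $m_+$ change by factors
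$1+o(1)$.

\emph{Step 4: the region $y\le1/2$.} Here $T^1$ is supported where $g_0$ is.
By \eqref{asym} and \eqref{Z}, at points where $T^1\ne0$,
$$
|s_\theta|\le C\eta^\gamma,\qquad s_z\asymp\eta^{\gamma-1},\qquad T^1_z>0,\qquad
-T^1_\theta/T^1_z\asymp\eta^{1-\gamma/2}/K_2,
$$
with constants independent of $K_2$. Note that $s_\theta$ may be positive.
Take $l=(-\sin\omega,\cos\omega)$ and $k=(-\cos\omega,-\sin\omega)$, with
$\omega=C_1\eta$ and $C_1$ large. Since $\gamma<2$,
$$
\vartheta=s_\theta\cos\omega+s_z\sin\omega\asymp\eta^\gamma,\qquad
A\asymp\eta,\qquad B\asymp\eta^{\gamma-1}.
$$
Thus $\sqrt{AB}/\vartheta\asymp\eta^{-\gamma/2}\asymp L^\gamma$, which
exceeds $L$. Also $T^1$ is a positive multiple of
$\sqrt B\,l+m\sqrt A\,k$ with $m\asymp1/K_2$. Fix $K_2$, and then $m_->0$,
so that $2m_-\le m\le1/4$. Let $H_-$ and $H_+$ be the unit vectors
corresponding to $m=m_-$ and $m=1/2$ at $\rho_*$. They satisfy (b), and the
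proposition is proved.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{proofthm}

We first replace $T^1$ by a stress which at each moment has the form
required in Proposition \ref{prop.pulse}. Let $\delta_n=2^{-n}$, and call
the time interval on which $\delta_{n+1}<\delta(t)\le\delta_n$ the $n$th
\emph{stage}. On this stage we measure length, time, velocity and stress in
the units $\delta_n$, $\delta_n^\gamma$, $\delta_n^{-a}$ and
$\delta_n^{1-a-\gamma}$. The equation
$(\partial_t+\nu\Lambda^\gamma)U=\cD T$ is unchanged. The Navier-Stokes
operator, divided by $\delta_n^{-2a-1}$, becomes
$$
\epsilon(\partial_t+\nu\Lambda^\gamma)u+u\cdot\nabla u+\nabla p,\qquad
\epsilon=\delta_n^{1+a-\gamma}.
$$
Because $a>\gamma-1$, we have $\epsilon\to0$ and $L\asymp\log^2\epsilon$.
These units differ from those of the profiles by bounded factors, and
$\Omega$ and $s$ acquire the same factor. So Proposition \ref{prop.column}
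holds in them after increasing $C_0$.

Let $1\ll p_1\ll p_2$ be constants, and put $\ell=L^{-p_1}$ and
$J_j=[(j-1)\ell,(j+1)\ell]$. Then $\sum_j\chi_{J_j}^2=1$. Divide the stage
into equal intervals $I'$ of length comparable to $L^{-p_2}$. Fix one of
them, with left endpoint $t'$. For each $j$ such that $T^1(t',\cdot)$ is not
identically zero on $J_j$, choose $r_j\in J_j$ with $T^1(t',r_j)\neq0$. By
Proposition \ref{prop.column}(b),
$$
T^1(t',r)=\lambda_{j,+}(r)H_{j,+}+\lambda_{j,-}(r)H_{j,-}\quad\text{on }J_j,
$$
where $\lambda_{j,\pm}\ge0$ are tame with bounds independent of $p_1$ and
$p_2$. There are at most $C/\ell$ pairs $(j,\pm)$. Divide $I'$ into equal
subintervals, one for each pair. On the subinterval $I$ assigned to
$(j,\pm)$ put
\begin{equation}\label{T2}
T^2=\frac{|I'|}{\int\chi_I^2\,dt}\,\chi_I(t)^2\chi_{J_j}(r)^2
\bigl(\lambda_{j,\pm}(r)+L^{-p_2}\bigr)H_{j,\pm}.
\end{equation}
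We do this on all stages $n\ge n_0$, with $n_0$ large, and put $T^2=0$ on
the earlier ones. Then $T^2$ is smooth on $[-1,0)$ and has a tame profile.
Hence so does $U^2=\cE[T^2]$.

The mean of $T^2$ over $I'$ is
$T^1(t')+L^{-p_2}\sum\chi_{J_j}^2H_{j,\pm}$. The integrals of $T^1$ and
$T^2$ over any subinterval of $I'$ are $O(|I'|L^C\ell^{-4})$ in $C^4$. Let
$\Theta(t)$ be the integral of $\cD(T^2-T^1)$ from the beginning of the
stage to $t$. It follows that
$$
\|\Theta(t)\|_{C^3(\bR^2)}\le L^{C+4p_1-p_2}\le L^{-C_0-2}
$$
if $p_2$ is large. In $\cE[T^2-T^1]$ we integrate by parts in time on each
stage, and use $\|\Lambda^\gamma\Theta\|_{C^1}\le C\|\Theta\|_{C^3}$. For
$t$ in the $n$th stage and $i=0,1$, this gives in the original units
\begin{equation}\label{close}
\begin{aligned}
\|\nabla^i(U^2-U^1)(t)\|_{L^\infty}
&\le C+C\sum_{n'\le n}\delta_{n'}^{-a-i}(n'+2)^{-2C_0-4}\\
&\le C\delta_n^{-a-i}L^{-C_0-2}.
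\end{aligned}
\end{equation}
The gradient of a columnar field controls $\Omega$ and $s$. Moreover, $U^1$
is tame with bounds independent of $p_1$ and $p_2$, and $r_j\ge cL^{-2}$.
So, for large $p_1$ and $n$, the field $U^2$ satisfies \eqref{frozen} on each
rectangle $I\times J_j$, with $r_0=r_j$ and with $(\Omega_0,s_0)$ the values
of $U^1$ at $(t',r_j)$. By \eqref{T2}, the other hypotheses of Proposition
\ref{prop.pulse} hold too, with constants independent of $n$ and of the
rectangle.

We can therefore choose $n_1\ge n_0$ and integers $N_n\to\infty$, growing so
slowly that Proposition \ref{prop.pulse} applies with $N=N_n$ to every
rectangle of every stage $n\ge n_1$. On the corresponding time intervals let
$(u,p)$ be given by that proposition. In the original units these fields
have period $2\pi\delta_n$ in $z$, so they are defined on $\bR^2\times\bT$.
Before stage $n_1$ put $u=U^2$ and $\nabla p=-U^2\cdot\nabla U^2$. The
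corrections vanish near the ends of their time intervals. Thus
$u\in C^\infty([-1,0);H^\infty)$, and $u=0$ near $t=-1$. Define
$$
f=u_t+u\cdot\nabla u+\nu\Lambda^\gamma u+\nabla p\in C^\infty([-1,0);H^\infty).
$$
For each fixed $m$ and all large $n$, the $C^m_tH^m_x$ norm of $f$ on the
$n$th stage is at most
$$
\delta_n^{-C(m+1)}\,\delta_n^{(1+a-\gamma)N_n}.
$$
This tends to zero faster than any power of $|t|$. So $f$, extended by zero
for $t\ge0$, belongs to $C_c^\infty((-1,\infty);H^\infty)$.

The energy bound now follows from the energy identity. By Proposition
\ref{prop.column}, \eqref{close} and the bound $|v|+|w|\le\epsilon^{1/4}$,
we have $|u|\le C\delta^{-a}$ everywhere. For $t$ close to $0$ we also have
$|u|\ge c\delta^{-a}$ on the whole cylinder $r=\delta$. This gives
\eqref{rate} and the last assertion of the theorem. \qed

\section{Proof of Corollary \ref{cor1}}\label{proofcor}

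It suffices to treat $d=3$, since a solution on $\bT^3$ is also a solution on
$\bT^d$. Let $(u,p,f)$ be as in the previous section, with $n_1$ so large
that all waves are supported in $r\le1/2$. Write $u=\bar u+w$, where
$\bar u$ is columnar. The support of $w(t)$ shrinks to the axis and its
$L^2$ norm is bounded, so $w(t)\to0$ in $L^1$. By \eqref{reynolds},
\begin{equation}\label{ubar}
(\partial_t+\nu\Lambda^\gamma)\bar u=\cD\cT(w,w)+\bar f_h.
\end{equation}
Here $\bar f_h$ is the Leray projection of $\bar f$, so it lies in
$C^\infty([-1,0];H^\infty)$. The stress $\cT(w,w)$ is bounded in $L^1$ and
supported in $r\le1/2$. The gradient of the kernel of
$e^{-t\Lambda^\gamma}$ on $\bR^2$ belongs to $L^1((0,1)\times\bR^2)$. All
space derivatives of this kernel are bounded and uniformly continuous on
$(0,1)\times\{|x|\ge1/2\}$. By Duhamel's formula, $\bar u$ is therefore
continuous on $[-1,0]$ with values in $L^1_{\rm loc}$ and in
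$C^m_b(\{r\ge1\})$, for every $m$.

Let $\psi(r)$ be a smooth cutoff, equal to $1$ for $r\le2$ and supported in
$r<3$. The field $u^\flat=\psi\bar u+w$ is divergence free, and
$u^\flat\cdot\nabla u^\flat-u\cdot\nabla u$ is a radial gradient. By
\eqref{ubar}, $u^\flat$ solves the equations with a pressure that vanishes
for $r\ge3$ and with the force
$$
f^\flat=f-(1-\psi)\bar f_h+\nu(1-\psi)\Lambda^\gamma\bar u
-\nu\Lambda^\gamma\bigl((1-\psi)\bar u\bigr).
$$
The kernel of $\Lambda^\gamma$ is smooth off the diagonal, so
$f^\flat\in C([-1,0];C^m_b)$ for every $m$. For $r\ge4$ we have
$f^\flat=\nu\Lambda^\gamma u^\flat$, where $u^\flat$ is bounded in $L^1$.
Hence all space derivatives of $f^\flat$ are $O(r^{-2-\gamma})$, uniformly
in $t$.

Now sum the translates of $u^\flat$, of its pressure and of $f^\flat$ over the
lattice $2\pi\bZ^2$. The translates of $u^\flat$ have disjoint supports,
because $3<\pi$. We obtain a solution on $\bT^3$ which satisfies
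\eqref{rate}. Its force is smooth for $t<0$ and belongs to
$C([-1,0];C^\infty(\bT^3))$. For $t>0$ we continue the force by its value at
$t=0$ times a cutoff in time. \qed

\end{document}
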